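# A forward-backward algorithm for submodular maximization with matroid constraints in an optimal number of adaptive rounds via variable augmentation

Claude

*Autonomous unpublished manuscript*

**Abstract.** This paper determines how many rounds of parallel value queries are needed to maximize a submodular function over a matroid on $n$ elements, up to a constant factor. The best upper bounds known to us for the ratio $1-1/e-\varepsilon$ are $O(\varepsilon^{-2}\log n)$ for a cardinality constraint and $O(\varepsilon^{-3}\log^2 n)$ for a matroid, while the known lower bound is $\Omega(\log n/\log\log n)$. We give a polynomial-time algorithm that attains this ratio for monotone functions, and $1/e-\varepsilon$ for non-monotone functions, on every matroid in $O(\varepsilon^{-1}\log n/\log\log n)$ rounds. This matches the lower bound for every fixed $\varepsilon$. Each variable is replaced by several copies with their own step-sizes, and the copies are updated by a forward-backward step. The metric of this step is designed so that a gradient taken in advance certifies the gain of the move. A second algorithm, based on local search, raises the non-monotone ratio to $0.385$ in $O(\log n/\log\log n)$ rounds.

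## 1. Introduction

Many selection and allocation problems, such as sensor placement, data summarization and the assignment of goods to agents, ask for an independent set of a matroid that maximizes a submodular function. For monotone functions the continuous greedy method attains the ratio $1-1/e$ (Calinescu et al., 2011), and polynomially many value queries cannot do better (Nemhauser and Wolsey, 1978). However, greedy methods are highly sequential. When an evaluation is slow but many can run at once, the relevant cost is the *adaptivity*, that is, the number of rounds of simultaneous queries.

Balkanski and Singer (2018) introduced this measure and showed that a constant ratio requires $\Omega(\log n/\log\log n)$ rounds, even under a cardinality constraint. For that constraint, the ratio $1-1/e-\varepsilon$ was reached in $O(\varepsilon^{-2}\log n)$ rounds by Balkanski et al. (2019a), Chekuri and Quanrud (2019a), Ene and Nguyen (2019) and Fahrbach et al. (2019). Li et al. (2020) proved that the number of rounds must grow polynomially in $1/\varepsilon$.

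The works closest to ours treat general matroids. For fixed $\varepsilon$, Balkanski et al. (2019b) use $O(\log n\log k)$ rounds on a matroid of rank $k$, and Chekuri and Quanrud (2019b) also obtain polylogarithmic adaptivity. Ene et al. (2019) use $O(\varepsilon^{-3}\log^2n)$ rounds, with the ratio $1/e-\varepsilon$ in the non-monotone case. These results leave three questions. Do matroids need a second logarithm? Is the true order $\log n$ or $\log n/\log\log n$? Can the ratio $1/e$ be exceeded with polylogarithmic adaptivity?

We answer them with a design that resembles one that Yi and Pavel (2017) used to compute generalized Nash equilibria. They replace a shared variable by local copies, and then choose the metric of a forward-backward iteration so that a coupled implicit step becomes explicit, with a separate step-size for each copy. Their copies belong to the agents of a network. Ours belong to the possible scales of a marginal value, so that all scales are processed at once. The operator here is not monotone, so the analysis differs from theirs.

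Relative to the best published bounds known to us, the contributions are as follows.

(i): For every matroid, the ratios $1-1/e-\varepsilon$ (monotone) and $1/e-\varepsilon$ (non-monotone) are attained in $O(\varepsilon^{-1}\log n/\log\log n)$ rounds. This improves the dependence on both $n$ and $\varepsilon$, even for a cardinality constraint.

(ii): For monotone functions and every fixed ratio in $(0,1-1/e)$, the adaptivity is therefore $\Theta(\log n/\log\log n)$.

(iii): For non-monotone functions, the ratio $0.385$ of the sequential algorithm of Buchbinder and Feldman (2019) is attained in $O(\log n/\log\log n)$ rounds.

Several ingredients come from earlier work. The outer update is the measured continuous greedy update of Feldman et al. (2011), and gradients at a look-ahead point appear in Ene et al. (2019). Weighted entropies and copies with different step-sizes are used in online learning (Bubeck et al., 2017; Chen et al., 2021). The large multiplicative updates are in the spirit of the reweighting method of Clarkson (1995).

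Section 2 collects background, and Section 3 states the problem and the main algorithm. Section 4 develops the algorithm as a forward-backward method, and Section 5 proves (i) and (ii). Section 6 proves (iii). Section 7 gives two applications, and Section 8 concludes.

## 2. Notation and preliminary background

*Notation:* Let $\mathcal N=\{1,\dots,n\}$ with $n\ge2$. The indicator vector of a set $S$ is $\mathbf 1_S$, and $e_i$ is a unit vector. Vector inequalities are componentwise, $x\circ y$ is the componentwise product, and
$$x\oplus y=x+(\mathbf 1-x)\circ y.$$
The operation $\oplus$ is commutative and associative on $[0,1]^n$. A set $C$ of nonnegative vectors is *down-closed* if $0\le y\le x\in C$ implies $y\in C$. Logarithms are natural unless a base is shown.

### 2.1. Submodular functions

A function $f:2^{\mathcal N}\to\mathbf R_+$ is *submodular* if $f(S)+f(T)\ge f(S\cup T)+f(S\cap T)$ for all $S,T$. It is *monotone* if $f(S)\le f(T)$ whenever $S\subseteq T$.

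Let the random set $R(x)$ contain each $i$ independently with probability $x_i$. The *multilinear extension* of $f$ is $F(x)=\mathbb E f(R(x))$, and
$$\partial_iF(x)=\mathbb E\big[f(R(x)\cup\{i\})-f(R(x)\setminus\{i\})\big].$$
By submodularity, $\nabla F$ is nonincreasing in $x$. Hence
$$\langle\nabla F(y),y-x\rangle\le F(y)-F(x)\le\langle\nabla F(x),y-x\rangle\qquad(x\le y).\tag{1}$$
Since $F$ is concave along rays and $F(0)\ge0$,
$$F(cx)\ge cF(x)\qquad(0\le c\le1).\tag{2}$$
The multilinear extension dominates the Lovász extension (Vondrák, 2013):
$$F(x)\ge\int_0^1f(\{i:x_i>\theta\})\,d\theta.\tag{3}$$
Applying (3) to the nonnegative submodular function $S\mapsto F(x\oplus\mathbf 1_S)$ gives
$$F(x\oplus y)\ge(1-\|y\|_\infty)F(x).\tag{4}$$

### 2.2. Matroids

The polytope of a matroid with independent sets $\mathcal I$ is $P=\mathrm{conv}\{\mathbf 1_I:I\in\mathcal I\}$. It is down-closed, and it has a polynomial-time separation algorithm given an independence oracle (Cunningham, 1984).

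**Lemma 2.1** (Chekuri et al., 2010; Vondrák, 2013). *There is a randomized polynomial-time procedure that makes no query to $f$ and turns any $x\in P$ into a set $I\in\mathcal I$ with $\mathbb Ef(I)\ge F(x)$.*

## 3. Problem formulation and parallel algorithm

### 3.1. Problem formulation

Given a nonnegative submodular function $f$ and a matroid, consider
$$f^*=\max_{I\in\mathcal I}f(I),\tag{5}$$
and fix an optimal set $O$. By Lemma 2.1, $F\le f^*$ on $P$.

In one *round*, an algorithm submits polynomially many sets and receives their values under $f$. These sets may depend only on the answers from earlier rounds.

**Remark 3.1.** As in the definition of adaptivity used in the works above, operations on the matroid are not counted as rounds. Such a convention is needed, since merely finding a basis can take polynomially many rounds of independence queries (Karp et al., 1988).

**Theorem 3.2** (Balkanski and Singer, 2018). *There is $c>0$ such that no randomized algorithm with at most $c\log n/\log\log n$ rounds attains the ratio $1/\log n$, with probability bounded away from zero, for all monotone submodular functions under a cardinality constraint.*

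**Assumption 1.** Every singleton is independent, and $\max\{f(\emptyset),f(\{1\}),\dots,f(\{n\})\}=1$.

This loses no generality. We delete the dependent singletons and rescale $f$ after one round. If the maximum is zero, then $f\equiv0$. Under Assumption 1, submodularity gives $0\le f\le n$ and $1\le f^*\le n$.

### 3.2. Parallel algorithm

Let $m=1+\lceil\log_2n\rceil$ and $L=\log(nm)>1$. Element $i$ receives $m$ copies $a=(i,l)$, $l=0,\dots,m-1$, and copy $a$ has the scale $\sigma_a=2^{-l}$. The copies share the constraint set
$$\Omega=\{z\in\mathbf R^{nm}_+:\Lambda z\in P\},\qquad(\Lambda z)_i=\sum_lz_{(i,l)}.$$
This set contains every $e_a$, and hence also their average $z_0=\frac1{nm}\mathbf 1$. The role of the metric is played by
$$D(y,z)=\sum_a\sigma_a\Big(y_a\log\frac{y_a}{z_a}-y_a+z_a\Big)\ge0.$$
Given $\varepsilon\in(0,1/4]$, define positive parameters $\tau,\gamma,\delta$ by
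$$\tau e^\tau=L,\qquad\gamma=\varepsilon e^{-\tau},\qquad\delta=\frac{\varepsilon\gamma}{10n}.\tag{6}$$

**Assumption 2.** A hat denotes an estimate whose error is at most $\delta$ in every coordinate.

In Section 5 these estimates are obtained by sampling.

Both algorithms of this paper use the following *forward phase*. Its inputs are $x\in[0,1]^n$, $z\in\Omega$ and a set $U\subseteq\mathcal N$ of active elements. It computes
$$
\begin{aligned}
&\tilde x=x\oplus\varepsilon(\mathbf 1_U\circ\Lambda z),\qquad q=(\mathbf 1-x)\circ\nabla F(\tilde x),\\
&V=\{i\in U:\hat q_i>0\},\qquad
g_{(i,l)}=\begin{cases}\min\{\hat q_i,\sigma_{(i,l)}\},&i\in V,\\0,&i\notin V.\end{cases}
\end{aligned}\tag{7}
$$

**Algorithm 3.3.**

*Input:* $x_0\in[0,1]^n$, $U\subseteq\mathcal N$, a stopping level $b\in[1/e,1]$ and a guess $v$ of $f^*$.

Start from $x_0$, $z_0$ and $\pi_0=1$. For $k=0,1,\dots$, while $(1-\varepsilon)\pi_k\ge b$, do the following.

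1. Compute $\tilde x_k,V_k,g_k$ from $(x_k,z_k,U)$ by (7).
2. *Long step.* If $\hat F(\tilde x_k)-\hat F(x_k)\ge\varepsilon v$, set
$$\pi_{k+1}=(1-\varepsilon)\pi_k,\qquad z_{k+1}=z_k,\qquad x_{k+1}=\tilde x_k.$$
3. *Short step.* Otherwise set $\pi_{k+1}=(1-\gamma)\pi_k$, $\tau_k=\tau/(e\pi_{k+1})$, and
$$z_{k+1}=\arg\max_{y\in\Omega}\big\{\tau_k\langle g_k,y\rangle-D(y,z_k)\big\},\tag{8}$$
$$x_{k+1}=x_k\oplus\gamma(\mathbf 1_{V_k}\circ\Lambda z_{k+1}).\tag{9}$$

*Output:* the last iterate $x_K$.

All points at which $F$ or $\nabla F$ is estimated in iteration $k$ are determined by $(x_k,z_k)$. Thus one iteration takes one round. Moreover $\pi_k\ge b\ge1/e$ throughout, so $\tau_k\le\tau$.

## 4. Algorithm development

By (1), the gain of an upward move is certified by the gradient at its *end point*. A safe greedy step is therefore implicit: the direction depends on a gradient that itself depends on the direction. This section shows how the copies and the metric remove that dependence.

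The optimality condition of (8) is
$$g_k\in N_\Omega(z_{k+1})+\tau_k^{-1}\sigma\circ(\log z_{k+1}-\log z_k),$$
where $N_\Omega$ is the normal cone. This is an entropic counterpart of the preconditioned forward-backward inclusion of Yi and Pavel (2017). The copies act as players with marginal utilities $g_a$, step-sizes $\tau_k/\sigma_a$ and the shared affine constraints $\Lambda z\in P$.

Capping $g_a$ at $\sigma_a$ keeps these step-sizes stable. The first lemma shows that the caps lose nothing, because one fixed choice of copies works for all iterates.

**Lemma 4.1.** *Suppose Assumptions 1 and 2 hold, and let $A\subseteq O$. There is $z^A\in\Omega$ with $\Lambda z^A=\mathbf 1_A$ such that:*

*(i): $D(z^A,z_0)\le4Lf^*$.*

*(ii): For every forward phase (7) with $A\subseteq U$,*
$$\langle g,z^A\rangle\ge(1-\varepsilon)F(x\oplus\mathbf 1_A)-F(\tilde x)-n\delta.$$

*(iii): $F(x\oplus\mathbf 1_A)\le F(x)+f^*$ for every $x\in[0,1]^n$.*

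**Proof:** For $i\in A$, put $A_i=A\cap\{1,\dots,i-1\}$ and $s_i=f(A_i\cup\{i\})-f(A_i)$. Submodularity and the optimality of $O$ give
$$0\le f(O)-f(O\setminus\{i\})\le s_i\le f(\{i\})-f(\emptyset)\le1,\qquad\sum_{i\in A}s_i\le f(A)\le f^*.$$
Let $a(i)$ be the copy of $i$ with the smallest scale that is at least $s_i$. Then $s_i\le\sigma_{a(i)}\le2s_i+1/n$. Set $z^A=\sum_{i\in A}e_{a(i)}$.

(i): We have $\langle\sigma,z^A\rangle\le2f^*+1\le3f^*$ and $\langle\sigma,z_0\rangle\le2/m\le1$. Hence $D(z^A,z_0)\le3Lf^*+1\le4Lf^*$.

(ii): By multilinearity,
$$F(\tilde x\oplus\mathbf 1_A)-F(\tilde x)=\sum_{i\in A}(1-\tilde x_i)\,\partial_iF(\tilde x\oplus\mathbf 1_{A_i}).\tag{10}$$
The derivative in the $i$th term is at most $\partial_iF(\mathbf 1_{A_i})=s_i$. It is also at most $\partial_iF(\tilde x)$. Since $0\le1-\tilde x_i\le1-x_i\le1$, this term is at most
$$\min\{s_i,\max\{q_i,0\}\}\le g_{a(i)}+\delta.$$
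Now sum over $i$, and use $F(\tilde x\oplus\mathbf 1_A)\ge(1-\varepsilon)F(x\oplus\mathbf 1_A)$, which follows from (4).

(iii): Write (10) with $x$ in place of $\tilde x$, and bound the $i$th term by $s_i$. $\Box$

The next lemma concerns the backward step. It allows an extra variable $u$, which is needed in Section 6. For (8), take $C=\Omega\times\{0\}$ and $r=0$.

**Lemma 4.2.** *Let $C\subseteq\Omega\times[0,1]^n$ be a down-closed polytope that contains every $(e_a,0)$. Let $0<z\in\Omega$, $0\le g\le\sigma$, $r\in\mathbf R^n$ and $0<t\le\tau$. If $(z^+,u^+)$ maximizes $t\langle g,y\rangle+t\langle r,u\rangle-D(y,z)$ over $(y,u)\in C$, then*
$$0<z^+\le e^\tau z,\tag{11}$$
*and for every $(y,u)\in C$,*
$$\langle g,z^+\rangle+\langle r,u^+\rangle\ge\langle g,y\rangle+\langle r,u\rangle-\frac{D(y,z)-D(y,z^+)}t-\delta.\tag{12}$$

**Proof:** The set $C$ contains $(z_0,0)$, and $-y_a\log y_a$ has infinite slope at zero. Hence $z^+>0$. The objective is strictly decreasing in $y_a$ beyond $z_ae^{tg_a/\sigma_a}\le e^\tau z_a$. Since $C$ is down-closed, (11) follows.

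The optimality condition is
$$t\langle g,y-z^+\rangle+t\langle r,u-u^+\rangle\le\sum_a\sigma_a(y_a-z_a^+)\log\frac{z_a^+}{z_a}.\tag{13}$$
Its right side equals $D(y,z)-D(y,z^+)-D(z^+,z)$. This gives (12), even without the term $\delta$. $\Box$

The analysis below uses only feasibility, (11) and (12). The term $\delta$ leaves room for an inexact solver.

By (11), every possible new iterate lies below the point $\tilde x$, whose gradient is already known. This is what makes the step explicit.

**Lemma 4.3.** *Suppose Assumption 2 holds. Consider a forward phase (7), let $z^+\in\Omega$ satisfy (11), and put $d=\mathbf 1_V\circ\Lambda z^+$. Then for every $0\le p\le x$,*
$$F\big(p+\gamma(\mathbf 1-x)\circ d\big)-F(p)\ge\gamma\big(\langle g,z^+\rangle-n\delta\big).$$

**Proof:** By (6) and (11), $\gamma d\le\varepsilon\mathbf 1_U\circ\Lambda z$. Thus $p+\gamma(\mathbf 1-x)\circ d\le\tilde x$. By (1), and because $\nabla F$ is nonincreasing, the left side is at least $\gamma\langle q,d\rangle$. Finally,
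$$\langle q,d\rangle\ge\langle\hat q,d\rangle-n\delta\ge\langle g,z^+\rangle-n\delta.\qquad\Box$$

**Remark 4.4.** The point $\tilde x_k$ is an inertial extrapolation along the previous direction, with the large coefficient $\varepsilon/\gamma=e^\tau$. The extrapolation will cost $O(\gamma e^\tau)f^*$, and the initial distance $D(z^A,z_0)$ will cost $O(\gamma L/\tau)f^*$. The choice $\tau e^\tau=L$ balances these two losses and produces the factor $\log\log n$.

## 5. Convergence analysis

We first prove one estimate that covers all our uses of Algorithm 3.3.

**Lemma 5.1.** *Suppose Assumptions 1 and 2 hold. Then Algorithm 3.3 has the following properties.*

*(i): It stops after $K\le1/\gamma\le2L/(\varepsilon\log L)$ iterations, and $x_K-x_0\in\log(1/b)P$. For every $k$, we have $\mathbf 1-x_k\ge\pi_k(\mathbf 1-x_0)$, and $x_k$ agrees with $x_0$ outside $U$.*

*(ii): Let $f^*\le v\le2f^*$ and $A\subseteq O\cap U$. Suppose that $F(x_k\oplus\mathbf 1_A)\ge c_0+c_1\pi_k$ for all $k$, and put $c=|c_0|+|c_1|$. Then*
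$$F(x_K)\ge bF(x_0)+(1-b)c_0+b\log(1/b)\,c_1-\varepsilon(3c+14f^*).\tag{14}$$

**Proof:** Put $h_k=\varepsilon$ for a long step and $h_k=\gamma$ for a short step, so that $\pi_{k+1}=(1-h_k)\pi_k$.

(i): We have
$$K\gamma\le\sum_kh_k\le\log(1/\pi_K)\le\log(1/b)\le1.$$
Also $1/\gamma=L/(\varepsilon\tau)$, and $L=\tau e^\tau\le e^{2\tau}$ gives $\tau\ge\frac12\log L$. Each step has the form $x_{k+1}=x_k\oplus h_kd_k$, where $d_k\in P$ is supported on $U$. The other claims follow, since $P$ is convex and down-closed.

(ii): Write $F_k=F(x_k)$, $D_k=D(z^A,z_k)$ and $B(p)=c_0+c_1p$. We claim that every step satisfies
$$F_{k+1}\ge(1-h_k)F_k+h_k\big[(1-\varepsilon)B(\pi_k)-3\varepsilon f^*\big]-\frac{e\varepsilon}L\pi_{k+1}(D_k-D_{k+1}).\tag{15}$$

In a long step, $D_{k+1}=D_k$. The test and Lemma 4.1(iii) give
$$F_{k+1}-F_k\ge\varepsilon v-2\delta\ge\varepsilon\big[F(x_k\oplus\mathbf 1_A)-F_k\big]-2\delta.$$
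Here $F(x_k\oplus\mathbf 1_A)\ge\max\{B(\pi_k),0\}\ge(1-\varepsilon)B(\pi_k)$ and $2\delta\le\varepsilon^2f^*$. So (15) holds.

In a short step, apply Lemma 4.3 with $p=x_k$, then (12) with $y=z^A$, and then Lemma 4.1(ii). This gives
$$\frac{F_{k+1}-F_k}\gamma\ge(1-\varepsilon)B(\pi_k)-F(\tilde x_k)-\frac{D_k-D_{k+1}}{\tau_k}-(2n+1)\delta.$$
Since the test failed, $F(\tilde x_k)\le F_k+2\varepsilon f^*+2\delta$. Moreover $(2n+3)\delta\le\varepsilon f^*$, and $\gamma/\tau_k=e\varepsilon\pi_{k+1}/L$ by (6). So (15) holds again.

Next, divide (15) by $\pi_{k+1}$, and note that
$$\frac{1-h_k}{\pi_{k+1}}=\frac1{\pi_k},\qquad\frac{h_k}{\pi_{k+1}}=\int_{\pi_{k+1}}^{\pi_k}\frac{dp}{p^2}.$$
On this interval, $(1-\varepsilon)B(\pi_k)\ge B(p)-2\varepsilon c$. Summing over $k$, with $D_0\le4Lf^*$ and $D_K\ge0$, yields
$$\frac{F_K}{\pi_K}\ge F_0+\int_{\pi_K}^1\frac{B(p)-2\varepsilon c-3\varepsilon f^*}{p^2}\,dp-4e\varepsilon f^*.$$
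Define $J(p)=pF_0+(1-p)c_0+p\log(1/p)\,c_1$. Multiplying by $\pi_K$ gives
$$F_K\ge J(\pi_K)-2\varepsilon c-(3+4e)\varepsilon f^*.$$
The stopping rule gives $b\le\pi_K\le b+\varepsilon$. Since $F_0\ge0$ and $p\log(1/p)$ is $1$-Lipschitz on $[1/e,1]$, we have $J(\pi_K)\ge J(b)-\varepsilon c$. As $3+4e<14$, (14) follows. $\Box$

The main result no longer needs Assumption 2 or a guess of $f^*$.

**Theorem 5.2.** *For every $\varepsilon\in(0,1/4]$, there is a randomized algorithm for (5) that runs in time polynomial in $n$ and $1/\varepsilon$ and uses at most*
$$\frac{2L}{\varepsilon\log L}+2=O\Big(\frac{\log n}{\varepsilon\log\log n}\Big)$$
*rounds. It returns $I\in\mathcal I$ with $\mathbb Ef(I)\ge(1/e-18\varepsilon)f^*$. If $f$ is monotone, then $\mathbb Ef(I)\ge(1-1/e-18\varepsilon)f^*$.*

**Proof:** Use one round to enforce Assumption 1. Run Algorithm 3.3 with $x_0=0$, $U=\mathcal N$ and $b=1/e$, simultaneously for all $v\in\{1,2,4,\dots,2^{m-1}\}$. By Lemma 5.1(i), every output lies in $P$. Round each output by Lemma 2.1, evaluate the resulting sets in one last round, and return the best.

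*Part 1: The ratio under Assumption 2.* One of the guesses lies in $[f^*,2f^*]$. For this guess, apply Lemma 5.1(ii) with $A=O$.

If $f$ is monotone, then $F(x_k\oplus\mathbf 1_O)\ge f^*$. Taking $(c_0,c_1)=(f^*,0)$ gives $F(x_K)\ge(1-1/e-17\varepsilon)f^*$.

In general $\|x_k\|_\infty\le1-\pi_k$, so (4) gives $F(x_k\oplus\mathbf 1_O)\ge\pi_kf^*$. Taking $(c_0,c_1)=(0,f^*)$ gives $F(x_K)\ge(1/e-17\varepsilon)f^*$.

*Part 2: Sampling.* Each value of $F$ or $\partial_iF$ is the mean of a random variable in $[-n,n]$, and one sample costs at most two queries. By Hoeffding's inequality and a union bound, polynomially many fresh samples per estimate make all estimates $\delta$-accurate with probability at least $1-\varepsilon$.

Consider the ideal process in which every inaccurate estimate is replaced by the exact value. It satisfies Assumption 2, and it coincides with the actual process with probability at least $1-\varepsilon$. Feasibility does not depend on the accuracy of the estimates. Hence sampling lowers the expected value by at most $\varepsilon f^*$.

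*Part 3: Running time.* It remains to solve the problem of Lemma 4.2, where $r$ is polynomially bounded. Taking $(y,u)=(e_a,0)$ in (13) gives
$$\sigma_a\log(z_a/z_a^+)\le t\langle g,z^+\rangle+t\langle r,u^+\rangle+\langle\sigma,z\rangle\le\mathrm{poly}(n).$$
Since $\sigma_a\ge1/(2n)$, all coordinates of all $z_k$ are at least $2^{-\mathrm{poly}(n,1/\varepsilon)}$.

The objective is $1/(2n)$-strongly concave in $y$ and linear in $u$. The ellipsoid method (Grötschel et al., 1988) therefore finds, in polynomial time, a feasible point at which $y$ and $\langle r,u\rangle$ are exponentially close to $z^+$ and $\langle r,u^+\rangle$. Truncating $y$ at $e^\tau z$ preserves feasibility and closeness. By the lower bound on the coordinates, polynomially many digits suffice for (11) and (12). $\Box$

**Corollary 5.3.** *Fix $\rho\in(0,1-1/e)$. The number of rounds needed to attain the expected ratio $\rho$ for monotone submodular functions is $\Theta(\log n/\log\log n)$, both for cardinality constraints and for general matroids.*

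**Proof:** The upper bound is Theorem 5.2. An algorithm with expected ratio $\rho$ attains the ratio $\rho/2$ with probability at least $\rho/2$, so Theorem 3.2 gives the lower bound. $\Box$

## 6. Parallel algorithm with local search

To exceed $1/e$, Buchbinder and Feldman (2019) first compute an approximate local maximum of $F$ by the method of Chekuri et al. (2014). They then steer the measured continuous greedy method away from it. Lemma 5.1 already parallelizes the second stage. This section parallelizes the first.

### 6.1. Algorithm and interpretation

A local search must remove mass as well as add it. We therefore augment the backward step with a variable $u$, which describes the part of the current point that is kept. Additions are priced by a gradient taken above the current point, and removals by a gradient taken below it.

**Algorithm 6.1.**

Use the parameters (6), and start from $x_0=0$ and $z_0$. Let $T=\lceil1/(\varepsilon\gamma)\rceil$. For $k=0,\dots,T-1$, do the following.

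1. Compute $\tilde x_k,V_k,g_k$ from $(x_k,z_k,\mathcal N)$ by (7). Estimate $r_k=\nabla F((1-\gamma)x_k)$.
2. Let $(z_{k+1},u_k)$ maximize $\tau\langle g_k,y\rangle+\tau\langle\hat r_k,u\rangle-D(y,z_k)$ over
$$C_k=\{(y,u):y\in\Omega,\ 0\le u\le x_k,\ u+(\mathbf 1-x_k)\circ\Lambda y\in P\}.$$
3. Put $d_k=\mathbf 1_{V_k}\circ\Lambda z_{k+1}$ and $u_k'=x_k\circ\mathbf 1_{\{i:\,\hat r_{k,i}>0\}}$. Let $x_{k+1}$ be the point with the largest $\hat F$ among
$$
\begin{aligned}
p^1&=(1-\gamma)x_k+\gamma\big(u_k+(\mathbf 1-x_k)\circ d_k\big),&\qquad p^3&=(1-\gamma)x_k,\\
p^2&=(1-\gamma)x_k+\gamma u_k',&p^4&=\tilde x_k/(1+\varepsilon).
\end{aligned}
$$

All four candidates lie in $P$, because $P$ is convex and down-closed. One iteration takes two rounds.

### 6.2. Convergence analysis

The iterates satisfy, on average, the two inequalities that hold at a local maximum.

**Lemma 6.2.** *Suppose Assumptions 1 and 2 hold. Let $w$ be drawn uniformly from the iterates $x_0,\dots,x_{T-1}$ of Algorithm 6.1. Then*
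$$\mathbb E\big[F(w\circ\mathbf 1_O)-F(w)\big]\le9\varepsilon f^*,\tag{16}$$
$$\mathbb E\big[F(w\oplus\mathbf 1_O)+F(w\circ\mathbf 1_O)-2F(w)\big]\le9\varepsilon f^*.\tag{17}$$

**Proof:** Fix $k$ and drop this index. Put $u^*=x\circ\mathbf 1_O$ and $\Delta=F(x_{k+1})-F(x)+2\delta$. Then $F(p^j)\le F(x)+\Delta$ for $j=1,\dots,4$.

*Part 1: Removals.* For $0\le y\le x$, the point $(1-\gamma)x+\gamma y$ lies between $p^3$ and $x$. Hence (1) gives
$$F\big((1-\gamma)x+\gamma y\big)-F(x)\ge-\gamma\langle r,x-y\rangle.\tag{18}$$
By (1) and (2),
$$(1-\gamma)\langle r,x-u^*\rangle\le F(p^3)-F\big((1-\gamma)u^*\big)\le F(p^3)-(1-\gamma)F(u^*).$$
Since $1/(1-\gamma)\le1+2\varepsilon$ and $F(p^3)\le f^*$, it follows that
$$\langle r,x-u^*\rangle\le F(x)+\Delta+2\varepsilon f^*-F(u^*).\tag{19}$$
The definition of $u'$ gives $\langle\hat r,u'-u^*\rangle\ge0$, so $\langle r,u'-u^*\rangle\ge-n\delta$. Combining (18) for $y=u'$ with (19) yields
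$$F(u^*)-F(x)\le(1/\gamma+1)\Delta+2\varepsilon f^*+n\delta.\tag{20}$$

*Part 2: Exchanges.* Apply (18) with $y=u$, and Lemma 4.3 with $p=(1-\gamma)x+\gamma u$. Together they bound $F(p^1)-F(x)$ from below, and give
$$\Delta/\gamma\ge\langle g,z_{k+1}\rangle+\langle\hat r,u-u^*\rangle-\langle r,x-u^*\rangle-2n\delta.$$
The pair $(z^O,u^*)$ lies in $C_k$, because $u^*+(\mathbf 1-x)\circ\mathbf 1_O=\mathbf 1_O$. Write $D_k=D(z^O,z_k)$. By (12) and Lemma 4.1(ii),
$$\Delta/\gamma\ge(1-\varepsilon)F(x\oplus\mathbf 1_O)-F(\tilde x)-\langle r,x-u^*\rangle-\frac{D_k-D_{k+1}}\tau-(3n+1)\delta.$$
Lemma 4.1(iii) gives $F(x\oplus\mathbf 1_O)\le2f^*$. By (2), $F(\tilde x)\le(1+\varepsilon)F(p^4)\le F(x)+\Delta+\varepsilon f^*$. Using also (19), we obtain
$$F(x\oplus\mathbf 1_O)+F(u^*)-2F(x)\le(1/\gamma+2)\Delta+\frac{D_k-D_{k+1}}\tau+5\varepsilon f^*+(3n+1)\delta.\tag{21}$$

*Part 3: Averaging.* The average of $\Delta$ over $k$ is at most $f^*/T+2\delta\le\varepsilon\gamma f^*+2\delta$, and $1/\gamma+2\le2/\gamma$. Furthermore,
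$$\frac{D_0}{\tau T}\le4\varepsilon^2f^*\le\varepsilon f^*,\qquad\frac{4\delta}\gamma+(3n+1)\delta\le\varepsilon f^*.$$
Averaging (20) and (21) therefore gives (16) and (17). $\Box$

The way the two stages are combined below, including the switching time, is due to Buchbinder and Feldman (2019).

**Theorem 6.3.** *There is a randomized polynomial-time algorithm for (5) that uses $O(\log n/\log\log n)$ rounds and returns $I\in\mathcal I$ with $\mathbb Ef(I)\ge0.385f^*$.*

**Proof:** Take $\varepsilon=10^{-5}$, $t=0.372$ and $\beta=e^{-t}$. Draw $w$ as in Lemma 6.2, and draw $Z=R(w)$. For every guess $v$ used in Theorem 5.2, run Algorithm 3.3 twice:

- from $0$, with $U=\mathcal N\setminus Z$ and $b=\beta$, obtaining $x'$;
- from $x'$, with $U=\mathcal N$ and $b=e^{t-1}$, obtaining $x''$.

By Lemma 5.1(i), $x''\in tP+(1-t)P=P$. Round $w$ and all the points $x''$, and return the best set. The number of rounds is $O(1/(\varepsilon\gamma))=O(\log n/\log\log n)$. Parts 2 and 3 of the proof of Theorem 5.2 apply unchanged. At a cost of $\varepsilon f^*$, we may therefore work under Assumption 2, and we consider a guess $v\in[f^*,2f^*]$.

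Suppose that $x_i\le1-\pi'$ for $i\in Z$ and $x_i\le1-\pi''$ for all $i$, where $\pi''\le\pi'\le1$. We claim that, for every set $A$,
$$F(x\oplus\mathbf 1_A)\ge\pi'f(A)-(\pi'-\pi'')f(A\cup Z).\tag{22}$$
To see this, apply (3) to $S\mapsto f(S\cup A)$. For $\theta\ge1-\pi''$ the level set $S$ is empty. For $1-\pi'\le\theta<1-\pi''$ it is disjoint from $Z$, so submodularity and $f\ge0$ give $f(S\cup A)\ge f(A)-f(A\cup Z)$. The remaining part of the integral is nonnegative, which proves (22).

In the first run, use (22) with $A=O\setminus Z$, $\pi'=1$ and $\pi''=\pi_k$. Then Lemma 5.1(ii) applies with
$$c_0=f(O\setminus Z)-f(O\cup Z),\qquad c_1=f(O\cup Z).$$
In the second run, use (22) with $A=O$, $\pi'=\pi_k$ and $\pi''=\beta\pi_k$. Then it applies with
$$c_0=0,\qquad c_1=f^*-(1-\beta)f(O\cup Z).$$

Define
$$\mu=\mathbb Ef(O\cup Z)=\mathbb EF(w\oplus\mathbf 1_O),\qquad\nu=\mathbb Ef(O\cap Z)=\mathbb EF(w\circ\mathbf 1_O).$$
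Since $\mu\le2f^*$, the expected error term in (14) is at most $29\varepsilon f^*$ in each run. Chain the two instances of (14), and use $f(O\setminus Z)\ge f^*-f(O\cap Z)$. This gives
$$
\begin{aligned}
\mathbb EF(x'')&\ge e^{t-1}\big[(2-t-\beta)f^*-(1-\beta)\nu-(2-t-2\beta)\mu\big]-58\varepsilon f^*\\
&\ge0.5009f^*-0.1331(\mu+\nu)-0.0327\nu-58\varepsilon f^*.
\end{aligned}
$$
By (16) and (17),
$$\mathbb EF(x'')+0.2989\,\mathbb EF(w)\ge(0.5009-60\varepsilon)f^*.$$
Hence one of $\mathbb EF(x'')$ and $\mathbb EF(w)$ is at least $0.5003f^*/1.2989>0.3851f^*$. Lemma 2.1 and the sampling loss of $\varepsilon f^*$ give the claim. $\Box$

## 7. Applications

**Example 7.1 (Welfare maximization).** Suppose that $M$ goods are to be divided among $N$ agents with nonnegative monotone submodular valuations. The allocations are the independent sets of a partition matroid on the $NM$ agent-good pairs, and the total welfare is monotone and submodular. By Theorem 5.2, a coordinator obtains a fraction $1-1/e-\varepsilon$ of the optimal welfare, in expectation, after
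$$O\Big(\frac{\log(NM)}{\varepsilon\log\log(NM)}\Big)$$
rounds of value queries to the agents.

**Example 7.2 (Shared capacity constraints).** Let $P=\{x\in[0,1]^n:Gx\le\mathbf 1\}$, where the entries of $G$ lie in $[0,1]$, and let $\mathcal I=\{I:\mathbf 1_I\in P\}$. Lemmas 4.1–4.3 and 5.1 do not use the matroid exchange property. Hence the same algorithm finds a *fractional* point $x\in P$ that attains the ratios of Theorem 5.2 against the best set in $\mathcal I$, up to $O(\varepsilon)$. The number of rounds does not depend on the number of rows of $G$.

## 8. Conclusions

Giving each variable one copy per scale, and updating the copies by a forward-backward step in a matching metric, yields an algorithm with $O(\varepsilon^{-1}\log n/\log\log n)$ rounds on every matroid. This settles the adaptivity of monotone submodular maximization at every fixed ratio below $1-1/e$. It also gives the ratio $0.385$ for non-monotone functions with the same optimal order in $n$.

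Three questions remain. The optimal dependence on $\varepsilon$ is not determined: for small $\varepsilon$, the lower bound of Li et al. (2020) grows as $\varepsilon^{-1/3}$, whereas our upper bound grows as $\varepsilon^{-1}$. We have not matched the sequential ratio $0.401$ of Buchbinder and Feldman (2024). Finally, our number of queries is polynomial but large, and we do not know whether nearly linearly many suffice with the same number of rounds.
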